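\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\numberwithin{equation}{section}

\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\D}{\mathbb D}
\newcommand{\Nbb}{\mathbb N}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\vac}{\mathbf 1}
\newcommand{\im}{\mathbf i}
\newcommand{\ovl}{\overline}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\bigbk}[1]{\big\langle #1\big\rangle}

\title{Geometric Positivity in Every Genus for Unitary Vertex Operator Algebras}
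\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Following Gui, the fusion of two unitary modules of a unitary vertex operator algebra (VOA) is called geometrically positive if the sewing of their basic conformal blocks along the vacuum module is reflection positive. We prove that geometric positivity holds on the double of every compact bordered Riemann surface, with any number of marked points, and that the resulting Hermitian form is always definite.

The VOA is only assumed to be simple and unitary. The modules are arbitrary unitary modules, and they may be twisted by non-commuting unitary automorphisms of any order. No rationality or cofiniteness is assumed, so the convergence of the sewing is part of the theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\V$ be a simple unitary vertex operator algebra (VOA). When $\V$ is strongly rational, the unitarity of its tensor category of modules is governed by the positivity of certain canonical Hermitian forms on the fusion products $\W_1\boxtimes\W_2$ \cite{Gui19}. In \cite{Gui23}, Gui translated this positivity into geometry. Each unitary module has a \textbf{basic conformal block}
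\[
\omega_{w,w'}(v)=\bigbk{Y(2^{L_0}e^{-\im L_1}v,\im)w\big|w'}.
\]
It lives on a sphere with a reflection: $w$ and $w'$ sit at a pair of mirror points, and $v\in\V$ sits on the equator. Sewing two such spheres along their vacuum points gives the power series
\begin{equation}\label{two}
\sum_e q^{|e|}\,\omega_{w_1,w_1'}(e^\sharp)\,\omega_{w_2,w_2'}(e),
\end{equation}
where $e$ runs through a homogeneous orthonormal basis of $\V$ (see the notations below). The fusion of $\W_1$ and $\W_2$ is \textbf{geometrically positive} if \eqref{two} is a positive form on $\W_1\otimes\W_2$ for $0<q<1$. For strongly rational $\V$ and unitarizable $\W_1\boxtimes\W_2$, Gui proved that this is equivalent to the positivity of the canonical form, and that it holds when $\W_1\boxtimes\W_2$ is irreducible \cite[Cor.~8.4, Thm.~8.6]{Gui23}.

Positivity had been proved earlier for many examples by operator algebraic methods, see \cite{Was98,Gui19,Ten24}. The recent preprint \cite{OAI26} treats all strongly rational unitary VOAs: their simple modules are unitarizable, and the canonical forms on their fusion products are positive.

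The series \eqref{two} raises three further questions. First, it makes sense for every unitary VOA. In this generality Tener conjectured the positivity of the corresponding algebraic form \cite{Ten18}. Second, it makes sense for twisted modules, which \cite{Gui23} proposes as the next case to study. Third, it is the simplest instance of a construction on the double of an arbitrary bordered surface, namely the instance of a disc with two marked points.

Our main result (Thm.~\ref{main} and Prop.~\ref{surfaces}) establishes geometric positivity in all three directions at once. \emph{Let $\V$ be any simple unitary VOA. Let $\Sigma$ be any connected compact Riemann surface with non-empty boundary, and attach arbitrary unitary twisted modules $\W_1,\dots,\W_n$ to interior points of $\Sigma$. Then the sewing of basic conformal blocks on the double of $\Sigma$ converges absolutely, and it is an inner product on $\W_1\otimes\cdots\otimes\W_n$.}

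The reason for positivity is the self-duality of one cone. The Hilbert space completion of $\V$ contains the \textbf{natural cone} of the von Neumann algebra of a semicircle. We show that every piece used in the sewing lies in this cone, or in a tensor power of it.

The main difficulty is to do so for the basic conformal block of a module about which nothing analytic is known. The key observation concerns the creation operator $C(w,z)$ of a quasi-primary vector $w$ of weight $h$. Up to explicit factors, $\|C(w,z)v\|^2$ is a polynomial in $|z|^2$. Unitarity and Bernstein's inequality force this polynomial to be controlled by its derivatives of order at most $2h$ at $|z|^2=1$. These derivatives are matrix elements of finitely many fields \emph{in the vacuum module}. In this way the energy bounds of $\V$ pass to the creation operators of all its unitary twisted modules (Thm.~\ref{energy}).

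We use two recent theorems about the vacuum module. One is the strong locality of simple unitary VOAs, for which we cite Wang and Yang \cite{WY26}. The other is the genus zero theory of Henriques and Tener \cite{HT26a,HT26b}. They are stated as Thm.~\ref{WY} and Thm.~\ref{HT}. The idea of deriving positivity from energy-bounded smeared intertwining operators comes from \cite{Was98,Gui19}. Comparing two expansions of a four-point function is the method of the conformal bootstrap, and is used for the vacuum module in \cite{WY26}. The use of modular theory in Prop.~\ref{cp} is adapted from the proof of \cite[Thm.~8.1]{CKLW18}.

Two natural problems are not treated here. We do not compare the forms given by different sewing presentations of the same surface, and we do not study the module structure on the completion of $\W_1\otimes\cdots\otimes\W_n$.

\subsection*{Notations}

We write $\Nbb=\{0,1,2,\dots\}$, and $\D$ is the open unit disc. Inner products are linear in the first variable. The letter $K$ denotes constants which may change from line to line.

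Throughout, $\V=\bigoplus_{n\in\Nbb}\V(n)$ is a simple unitary VOA with vacuum $\vac$, conformal vector $\mathbf c$ and PCT operator $\Theta$. We set
\[
v^\sharp=(-1)^{L_0}\Theta v.
\]
The symbol $\sum_e$ denotes a sum over a homogeneous orthonormal basis of $\V$, and $|e|$ is the weight of $e$. The completion of $\V$ is $\Hc$. Its space of $L_0$-smooth vectors is $\Hc^\infty$, and $\Hc^*$ is the space of bounded linear functionals on $\Hc$. For a module $\W$ we write $\Hc_\W$ and $\Hc_\W^\infty$. The projection onto $L_0$-weight $s$ is $P_s$. A dagger denotes the formal adjoint of an unbounded operator.

\section{Sewing basic conformal blocks}

\subsection{Unitary twisted modules}

Let $g$ be a unitary automorphism of $\V$, of finite or infinite order. For $\alpha\in\Rbb$ let $\V^\alpha=\ker(g-e^{2\pi\im\alpha})$. In a weak $g$-twisted module we have $Y(v,z)=\sum_{s\in\alpha+\Zbb}Y(v)_sz^{-s-1}$ for $v\in\V^\alpha$, subject to the truncation, vacuum and twisted Jacobi axioms (cf.~\cite{DLM98,Hua10}).

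\begin{df}
A \textbf{unitary twisted module} is a weak $g$-twisted module $\W$, for some unitary automorphism $g$, on which $L_0$ is diagonalizable with eigenvalues $\geq0$, together with an inner product satisfying
\begin{equation}\label{unit}
\bk{Y(v,z)w|w'}=\bigbk{w\big|Y(e^{\ovl zL_1}\ovl z^{-2L_0}v^\sharp,1/\ovl z)w'},\qquad\arg(1/\ovl z)=\arg z.
\end{equation}
The weight spaces may be infinite-dimensional. Ordinary unitary modules are included, with $g=1$.
\end{df}

A homogeneous vector killed by $L_1$ is called \textbf{quasi-primary}. Each homogeneous vector generates a unitary $\mathfrak{sl}_2$-module with finite-dimensional weight spaces. So $\W$ is spanned by the vectors $L_{-1}^jw$ with $w$ quasi-primary.

We use three standard consequences of the Jacobi identity. The first is
\begin{equation}\label{comm}
[Y(u)_r,Y(v)_s]=\sum_{i\geq0}\binom ri Y\big(Y(u)_iv\big)_{r+s-i}.
\end{equation}
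Second, if $u\in\V^\alpha$, $w\in\W$, and $\nu\in\alpha+\Zbb$ is large enough, then
\begin{equation}\label{assoc}
(z+y)^\nu Y(Y(u,y)v,z)w=(y+z)^\nu Y(u,y+z)Y(v,z)w,
\end{equation}
where binomials are expanded in non-negative powers of the second summand. Third, for real $0<y-z<z$ we have an equality of absolutely convergent series
\begin{equation}\label{ope}
\bk{Y(u,y)Y(v,z)w|w'}=\sum_{j\in\Nbb}\bigbk{Y\big(P_jY(u,y-z)v,z\big)w\big|w'}.
\end{equation}
We also use $e^{aL_1}\lambda^{L_0}=\lambda^{L_0}e^{a\lambda L_1}$ and the following formulas of \cite{FHL93}, whose proofs need only \eqref{comm} for $u=\mathbf c$ and the translation property:
\begin{equation}\label{mob}
\begin{gathered}
\lambda^{L_0}Y(v,y)\lambda^{-L_0}=Y(\lambda^{L_0}v,\lambda y),\qquad e^{aL_{-1}}Y(v,y)e^{-aL_{-1}}=Y(v,y+a),\\
e^{aL_1}Y(v,y)e^{-aL_1}=Y\Big(e^{a(1-ay)L_1}(1-ay)^{-2L_0}v,\frac y{1-ay}\Big).
\end{gathered}
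\end{equation}

\subsection{Real charts and sewing}

If $f$ is univalent near $0$, let $f_*$ be Huang's change-of-coordinate operator on $\V$ attached to $f-f(0)$ \cite{Hua97}. It is written $\mathcal U(f-f(0))$ in \cite{Gui23}. The M\"obius map
\[
\gamma(t)=\frac{t+\im}{1+\im t}
\]
sends the lower half-plane onto $\D$, the point $-\im$ to $0$, and $(-1,1)$ onto the open upper semicircle $I$. We have $\gamma_*=2^{L_0}e^{-\im L_1}$. The next definition extends \cite[Thm.~6.11]{Gui23} to twisted modules.

\begin{df}
The \textbf{basic conformal block} of a unitary twisted module $\W$ is
\[
\omega_{w,w'}(v)=\bk{Y(\gamma_*v,\im)w|w'}\qquad(v\in\V,\ w,w'\in\W,\ \arg\im=\pi/2).
\]
\end{df}

Let $f=(f_1,\dots,f_k)$ be maps $\ovl\D\to\D$ which are univalent near $\ovl\D$ and have disjoint images. Set
\begin{equation}\label{Yf}
Y_f(v_1\otimes\cdots\otimes v_k)=Y(f_{1*}v_1,f_1(0))\cdots Y(f_{k*}v_k,f_k(0))\vac,\qquad \Gamma_f=\bk{Y_f(\cdot)|\vac}.
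\end{equation}
Here each homogeneous component of the product is understood as a rational function of the points. Thus $\Gamma_f$ is the vacuum conformal block of the sphere with local coordinates $f_j^{-1}$. We call $f_j$ a \textbf{real chart} if $f_j(\ovl t)=\ovl{f_j(t)}$ and $f_j'(0)>0$.

\begin{df}
A \textbf{sewing datum} consists of integers $n,p\geq0$, real charts $f_1,\dots,f_{n+2p}$ with disjoint images, unitary twisted modules $\W_1,\dots,\W_n$, and unitary automorphisms $g_1,\dots,g_p$ of $\V$. Put
\[
\xi_{w,w'}(q)=\sum_eq^{|e|}\omega_{w,w'}(e^\sharp)\,e,\qquad E_g(q)=\sum_eq^{|e|}\,ge\otimes e^\sharp.
\]
The \textbf{sewn form} is the sesquilinear form on $\W_\bullet=\W_1\otimes\cdots\otimes\W_n$, with values in $\Cbb[[q_1,\dots,q_{n+p}]]$, given by
\begin{equation}\label{B}
B_q(w_1\otimes\cdots\otimes w_n,\,w_1'\otimes\cdots\otimes w_n')=\Gamma_f\Big(\bigotimes_{j=1}^n\xi_{w_j,w_j'}(q_j)\otimes\bigotimes_{j=1}^pE_{g_j}(q_{n+j})\Big).
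\end{equation}
\end{df}

The tensor $\sum_eq^{|e|}e\otimes e^\sharp$ glues two local parameters by $tt'=-q$. For $q>0$ this gluing respects the lower half-planes. So \eqref{B} is the sewing of $\Gamma_f$ with $n$ basic conformal blocks, and $p$ times with itself.

Let all $q_j\in(0,1)$. The first $n$ sewings leave the surface unchanged and create the mirror points $f_j(\mp\im q_j)$, which carry $w_j$ and $w_j'$. The last $p$ sewings create handles. The result has genus $p$. It is the double of the part $\Sigma_q$ that comes from the closed lower half-plane, and $\Sigma_q$ has $n$ interior marked points. The twists of the $\W_j$ and the automorphisms $g_j$ prescribe arbitrary monodromies along free generators of the fundamental group of the punctured $\Sigma_q$.

\subsection{Main results}

\begin{thm}\label{main}
For every simple unitary VOA $\V$ and every sewing datum, the series \eqref{B} converges absolutely for $q\in\D^{n+p}$. For every $q\in(0,1)^{n+p}$, the form $B_q$ is Hermitian and positive definite on $\W_\bullet$.
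\end{thm}

For $n=0$ the last assertion means that $B_q$ is a strictly positive number. The proof is given in Sec.~\ref{proof}. The theorem covers all moduli:

\begin{pp}\label{surfaces}
Every connected compact Riemann surface $\Sigma$ with non-empty boundary and $n$ distinct interior marked points is isomorphic to some $\Sigma_q$.
\end{pp}

\begin{proof}
Write the interior of $\Sigma$ as the quotient of the lower half-plane by a free Fuchsian group of rank $p$. Cut $\Sigma$ into a disc along $p$ disjoint complete geodesics with distinct endpoints on the boundary. After a small perturbation they miss the marked points. A lift of this disc is the part of the lower half-plane outside $2p$ disjoint closed round discs $D_j,D_j'$ symmetric in $\Rbb$, and we may assume that these discs are bounded. There are generators $\sigma_j\in PSL_2(\Rbb)$ mapping the exterior of $D_j$ onto the interior of $D_j'$.

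Let $D_j$ have center $c_j$ and radius $R_j$. For $q_{n+j}<1$ close to $1$, the maps
\[
f_{n+2j-1}(t)=c_j+R_jt/\sqrt{q_{n+j}},\qquad f_{n+2j}(t)=\sigma_jf_{n+2j-1}(-q_{n+j}/t)
\]
send $\ovl\D$ onto disjoint discs which miss the lifted marked points $z_1,\dots,z_n$. Their sewing reproduces $\Sigma$.

Join the points $z_j$ to $\Rbb$ by disjoint arcs in the lower half-plane which avoid these discs. The union of the $j$-th arc with its mirror image has a thin symmetric neighborhood bounded by an analytic Jordan curve. Choose its Riemann map $f_j$ to be real and increasing on $[-1,1]$. After composing with an automorphism of $\D$ fixing $\pm1$, we have $z_j=f_j(-\im q_j)$ for some $q_j\in(0,1)$. Finally, multiply all the maps by a small positive constant so that their images lie in $\D$.
\end{proof}

\section{Energy bounds for creation operators}

In this section and in Sec.~\ref{basiccone}, $\W$ is a unitary $g$-twisted module. We need the following result on the vacuum module.

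\begin{thm}[{\cite[Thm.~1.1]{WY26}}]\label{WY}
Every simple unitary VOA $\V$ is strongly local in the sense of \cite{CKLW18}. Thus for each $u\in\V$ there is $K$ such that
\[
\|Y(u)_sv\|\leq K(1+|s|)^K\|(1+L_0)^Kv\|\qquad(s\in\Zbb,\ v\in\V),
\]
and the closures of the smeared vertex operators generate a conformal net $\Ac$ on $\Hc$.
\end{thm}

\subsection{A lemma on polynomials}

\begin{lm}\label{poly}
Let $s\geq0$, and let $k>s$ be an integer. There is $K=K(s,k)$ with the following property. Let $G$ be a polynomial of degree at most $N$, where $N\geq2$. Assume that $F(x)=(1-x)^{-s}G(x)=\sum_la_lx^l$ has coefficients $a_l\geq0$. Then
\[
a_l\leq K(N+l)^K\max_{j<k}|G^{(j)}(1)|.
\]
\end{lm}

\begin{proof}
Let $A$ be the maximum in the statement, let $\|G\|=\max_{|x|\leq1}|G(x)|$, and let $\rho=1-1/N$. On the circle $|x|=\rho$ we have $|G|\leq2^sF(\rho)$. Since $\rho^{-N}\leq4$, the maximum principle for $x^{-N}G(x)$ outside this circle gives $\|G\|\leq2^{s+2}F(\rho)$.

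Bernstein's inequality gives $\|G^{(k)}\|\leq N^k\|G\|$. As $F$ is increasing on $[0,1)$, Taylor's formula shows for $0<\varepsilon\leq1/N$ that
\[
\|G\|\leq2^{s+2}F(1-\varepsilon)\leq2^{s+2}\varepsilon^{-s}\big(3A+(N\varepsilon)^k\|G\|\big).
\]
Choose $\varepsilon$ by $2^{s+2}N^k\varepsilon^{k-s}=1/2$. Then $\varepsilon\leq1/N$, and the last term is absorbed by the left side. Hence $\|G\|\leq KN^KA$. Finally $a_l\leq3F(1-\frac1{l+2})\leq3(l+2)^s\|G\|$.
\end{proof}

\subsection{Creation operators}

Let $w,w'\in\W$ be quasi-primary of weights $h,h'$. The \textbf{creation operator} of $w$ is
\[
C(w,z)v=e^{-zL_{-1}}Y(v,z)w\qquad(v\in\V).
\]
It inserts $w$ at the point $-z$. With this sign no phases appear in the twisted case.

\begin{lm}\label{skew}
Put $x=z\ovl{z'}$. As formal series in $z$ and $\ovl{z'}$, the pairing $\bk{C(w,z)v|C(w',z')v'}$ equals
\[
(1-x)^{-h-h'}\bigbk{Y\big((1-x)^{L_0}e^{-\ovl{z'}L_1}v,z\big)w\,\big|\,Y\big((1-\ovl x)^{L_0}e^{-\ovl zL_1}v',z'\big)w'}.
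\]
\end{lm}

\begin{proof}
The $\mathfrak{sl}_2$ relations give
\begin{equation}\label{sl2}
e^{-\ovl{z'}L_1}e^{-zL_{-1}}=(1-x)^{-L_0}e^{-zL_{-1}}e^{-\ovl{z'}L_1}(1-x)^{-L_0}.
\end{equation}
By \eqref{mob} and $L_1w=0$,
\[
e^{-\ovl{z'}L_1}(1-x)^{-L_0}Y(v,z)w=(1-x)^{-h}Y\big((1-x)^{L_0}e^{-\ovl{z'}L_1}v,z\big)w.
\]
Move the first two factors on the right of \eqref{sl2} to the second argument of the inner product, and apply the same formula there.
\end{proof}

\begin{thm}\label{energy}
For each quasi-primary $w\in\W$ there is $K$ such that
\[
\sum_{l\leq s<l+1}\|P_sC(w,1)v\|^2\leq K(1+n+l)^K\|v\|^2\qquad(n,l\in\Nbb,\ v\in\V(n)).
\]
\end{thm}

\begin{proof}
If $v\in\V^\alpha$, the weights occurring in $C(w,z)v$ lie in $h-\alpha+\Zbb$. Different eigenspaces of $g$ thus have orthogonal images. So we may assume that $v\in\V(n)\cap\V^\alpha$ is a unit vector. Let $\beta\in[0,1)$ be congruent to $h-\alpha$ modulo $\Zbb$, and define the formal series
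\[
G(x)=(1-x)^{2h}\sum_{l\in\Nbb}\|P_{\beta+l}C(w,1)v\|^2x^l.
\]
Let $z=\sqrt x$ and $b=(1-x)^{L_0}e^{-zL_1}v$. By Lem.~\ref{skew},
\begin{equation}\label{Gb}
x^{\beta-h-n}G(x)=\|Y(b,z)w\|^2.
\end{equation}

Step 1. We show that $G$ is a polynomial of degree at most $2n+2h$. Put $v_j=(-L_1)^jv/j!\in\V(n-j)$. Expanding \eqref{Gb} gives
\[
G(x)=\sum_{i,j=0}^nx^{i+j}(1-x)^{2n-i-j}\sum_{l\in\Nbb}c_{ij}(l)x^l,\qquad c_{ij}(l)=\bk{P_{\beta+l}Y(v_i,1)w|Y(v_j,1)w}.
\]
By \eqref{unit}, $c_{ij}(l)$ is a finite sum of terms $\bk{Y(u)_rY(v_i)_sw|w}$. Here $u$ is homogeneous of weight at most $n-j$, and $u$, $r-l$, $s+l$ do not depend on $l$. The vector $Y(u)_rw$ has weight $2h-\beta-l$, so it vanishes for $l>2h$. For such $l$ we may replace the product by the commutator. Then \eqref{comm} shows that $c_{ij}(l)$ is a polynomial in $l$ of degree less than $2n-i-j$. Hence $(1-x)^{2n-i-j}\sum_lc_{ij}(l)x^l$ is a polynomial of degree at most $2n-i-j+2h$. This proves the claim.

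Step 2. We expand $G$ at $x=1$. Define $u_j\in\V(j)$ by
\[
\bk{a|u_j}=\bk{Y(a,1)w|w}\qquad(a\in\V(j)).
\]
These vectors do not depend on $v$. Let $1/2<x<1$ and $\tau=(1-x)/x$, so that $1/z-z=\tau z$. Put $b'=e^{zL_1}z^{-2L_0}b^\sharp$. By \eqref{unit}, \eqref{ope} and \eqref{mob},
\[
\|Y(b,z)w\|^2=\sum_jz^{-j}\bk{Y(b',\tau z)b|u_j}=\sum_j\tau^j\bigbk{Y\big((\tau z)^{-L_0}b',1\big)(\tau z)^{-L_0}b\big|u_j}.
\]
Since $b^\sharp=(1-x)^{L_0}e^{zL_1}v^\sharp$, we have
\[
(\tau z)^{-L_0}b=z^ne^{-L_1}v,\qquad(\tau z)^{-L_0}b'=z^{-n}e^{L_1}v^\sharp.
\]
By unitarity and skew-symmetry in $\V$,
\[
\bk{Y(e^{L_1}v^\sharp,1)e^{-L_1}v|u_j}=\bk{v|e^{-L_{-1}}Y(v,1)u_j}=\bk{v|Y(u_j,-1)v}.
\]
Therefore
\begin{equation}\label{Gat1}
G(x)=x^{n+h-\beta}\sum_{j\in\Nbb}\Big(\frac{1-x}x\Big)^j\bk{v|Y(u_j,-1)v}.
\end{equation}

Step 3. Let $k=\lfloor2h\rfloor+1$. By \eqref{Gat1} and the energy bounds for $u_0,\dots,u_{k-1}$, we have $|G^{(j)}(1)|\leq K(1+n)^K$ for $j<k$, with $K$ independent of $n$ and $v$. Apply Lem.~\ref{poly} with $s=2h$ and $N=2n+k+1$.
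\end{proof}

\subsection{Boundedness of basic conformal blocks}

We keep the quasi-primary vectors $w,w'$, and put $d=h'-h$ and $\mu(v)=\bk{Y(v,1)w|w'}$. Define linear functionals on $\V$ by
\[
\psi_{a,b}(v)=\mu\big((a-b)^{L_0}e^{-bL_1}v\big).
\]
Note that $\psi_{a,a}=\bk{w|w'}\bk{\,\cdot\,|\vac}$. Taking $v'=\vac$ in Lem.~\ref{skew} gives
\begin{equation}\label{Cpsi}
\bk{C(w,z)v|C(w',z')\vac}=(1-z\ovl{z'})^{-h-h'}z^d\,\psi_{1/z,\ovl{z'}}(v).
\end{equation}

\begin{lm}\label{psi}
The map $(a,b)\mapsto\psi_{a,b}$ is holomorphic from $\D^2$ to $\Hc^*$.
\end{lm}

\begin{proof}
For $v\in\V(n)$, the function $\psi_{a,b}(v)$ is a homogeneous polynomial of degree $n$. Take $|z|=|z'|=\rho=1-\frac1{n+2}$ in \eqref{Cpsi}. By Thm.~\ref{energy} and the Cauchy--Schwarz inequality, $|\psi_{1,x}(v)|\leq K(1+n)^K\|v\|$ for $|x|=\rho^2$. Since $\rho^{-2n}\leq e^2$, a bound of the same form holds for $|x|=1$. By homogeneity and the maximum principle,
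\[
|\psi_{a,b}(v)|\leq K(1+n)^K\max(|a|,|b|)^n\|v\|.\qedhere
\]
\end{proof}

Let $u\in\V(m)$ be quasi-primary. Then $\bk{Y(u,y)w|w'}=\mu(u)y^{d-m}$, and \eqref{mob} gives
\begin{equation}\label{psiu}
\psi_{a,b}(e^{tL_{-1}}u)=\mu(u)(a-b)^m(1+at)^{d-m}(1+bt)^{-d-m}.
\end{equation}
Set
\[
T_u(y,z,\zeta)=\mu(u)(y+z)^{d-m}(1+y\zeta)^{-d-m}(1-z\zeta)^{m-h-h'}.
\]
This function has the two expansions
\begin{align}
\bk{C(w,z)e^{yL_{-1}}u|C(w',\ovl\zeta)\vac}&=T_u(y,z,\zeta)&&(|y|<|z|<1/|\zeta|),\label{T1}\\
\bk{Y(u,y)e^{-zL_{-1}}w|e^{-\ovl\zeta L_{-1}}w'}&=T_u(y,z,\zeta)&&(|z|<|y|<1/|\zeta|).\label{T2}
\end{align}
The first follows from \eqref{Cpsi} and \eqref{psiu}, and the second from \eqref{mob} and \eqref{sl2}. We use them only when $y+z$ and the larger of $y,z$ lie in the upper half-plane. Then all powers are principal values.

Fix $0<r<1$ and put $\gamma_r(t)=\gamma(rt)$. Let $H$ be the half-plane $\mathrm{Im}\,z>-\frac{1-r}{1+r}$. For $z,\ovl\zeta\in H$ with $|z\zeta|<1$, define
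\begin{equation}\label{Lambda}
\Lambda_{z,\zeta}=(1-z\zeta)^{-h-h'}(\im+z)^d(1+\im\zeta)^{-d}\,\psi_{a,b},\qquad a=r\frac{1+\im z}{\im+z},\quad b=r\frac{\im+\zeta}{1+\im\zeta}.
\end{equation}
Here $a,b\in\D$. By Lem.~\ref{psi}, $(1-z\zeta)^{h+h'}\Lambda_{z,\zeta}$ is a holomorphic $\Hc^*$-valued function of $(z,\zeta)$ on the whole domain $z,\ovl\zeta\in H$.

\begin{pp}\label{bounded}
For $t\in(-1,1)$ and $z,\ovl\zeta\in H\cap\D$ we have
\begin{equation}\label{LT}
\Lambda_{z,\zeta}(e^{tL_{-1}}u)=\gamma_r'(t)^m\,T_u(\gamma_r(t),z,\zeta).
\end{equation}
The Taylor expansion of $\Lambda$ at the origin is
\begin{equation}\label{taylor}
\Lambda_{z,\zeta}=\sum_{j,k\in\Nbb}\frac{(-z)^j(-\zeta)^k}{j!\,k!}\,\omega_{L_{-1}^jw,\,L_{-1}^kw'}\circ r^{L_0}.
\end{equation}
In particular, for all $w_1,w_2\in\W$ the functional $\omega_{w_1,w_2}\circ r^{L_0}$ extends to an element $\omega^r_{w_1,w_2}$ of $\Hc^*$.
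\end{pp}

\begin{proof}
We have $\gamma_r'(t)=2r(1+\im rt)^{-2}$ and
\[
\gamma_r(t)+z=\frac{(\im+z)(1+at)}{1+\im rt},\quad 1+\zeta\gamma_r(t)=\frac{(1+\im\zeta)(1+bt)}{1+\im rt},\quad a-b=\frac{2r(1-z\zeta)}{(\im+z)(1+\im\zeta)}.
\]
So \eqref{LT} follows from \eqref{psiu}. The branches agree at $t=0$, and hence for all $t$, because $\gamma_r(t)+z$ stays in the upper half-plane.

By \eqref{mob}, $\omega_{w_1,w_2}(r^{L_0}e^{tL_{-1}}u)$ is the Taylor series in $t$ of $\gamma_r'(t)^m\bk{Y(u,\gamma_r(t))w_1|w_2}$. Comparing \eqref{T2} with \eqref{LT} thus proves \eqref{taylor} on the vectors $L_{-1}^iu$, which span $\V$.
\end{proof}

The next lemma moves $w'$ onto the other marked point. It will give definiteness.

\begin{lm}\label{collide}
Let $w_1\in\W$ be homogeneous of weight $h_1$, and let $w'$ be quasi-primary of weight $h'$. The $\Hc^*$-valued series
\[
\lambda_{w_1,w'}(\zeta)=\sum_k\frac{(-\zeta)^k}{k!}\omega^r_{w_1,L_{-1}^kw'}
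\]
continues analytically along the ray $-\im[0,\infty)$. In the norm of $\Hc^*$,
\[
\lim_{s\to+\infty}s^{h'-h_1}\lambda_{w_1,w'}(-\im s)=\bk{e^{\im L_1}w_1|w'}\,\bk{\,\cdot\,|\vac}.
\]
\end{lm}

\begin{proof}
By linearity we may take $w_1=L_{-1}^jw$ with $w$ quasi-primary of weight $h=h_1-j$. Then $\lambda_{w_1,w'}(\zeta)=(-\partial_z)^j\Lambda_{z,\zeta}|_{z=0}$, which gives the continuation.

As $\zeta=-\im s\to\infty$, the number $b$ tends to $-\im r$. This is also the value of $a$ at $z=0$. The leading term arises when all derivatives act on $(1-z\zeta)^{-h-h'}$. So the limit is
\[
\im^{j+d}(h+h')_j\bk{w|w'}\bk{\,\cdot\,|\vac},
\]
where $(\cdot)_j$ is the rising factorial. This equals the asserted limit, since $\bk{w|w'}=0$ unless $d=0$, $L_1^jL_{-1}^jw=j!(2h)_jw$, and $w'$ is orthogonal to $L_{-1}\W$.
\end{proof}

\section{The natural cone}

\subsection{Modular theory of the semicircle}

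Let $M=\Ac(I)$. Let $M_0$ be the union of the algebras of the arcs with closure in $I$. It is a strongly dense $*$-subalgebra of $M$. Let $U$ be the representation of the M\"obius group of $\D$ on $\Hc$, and let $S=J\Delta^{1/2}$ be the Tomita operator of $(M,\vac)$. By the Bisognano--Wichmann theorem \cite{BGL93}, $M'=\Ac(-I)$ and
\[
\Delta^{\im\lambda}=U(\delta_{2\pi\lambda})\quad(\lambda\in\Rbb),\qquad\text{where}\quad\delta_\lambda(t)=\frac{t+\tanh(\lambda/2)}{1+t\tanh(\lambda/2)}.
\]
Note that $\delta_{\im\pi/2}=\gamma$. For quasi-primary $u\in\V(m)$ and $\varphi\in C_c^\infty(-1,1)$, consider the smeared field
\[
A(u,\varphi)=\int\varphi(t)\gamma'(t)^mY(u,\gamma(t))\,dt
\]
on $\Hc^\infty$. Its closure is affiliated with $M$, and $A(u,\varphi)^\dagger=A(\Theta u,\ovl\varphi)$ by \eqref{unit}. Let $\Fc$ be the span of these operators. For $x$ in $M$ or in $\Fc$, set
\[
\iota(x)=\Delta^{1/4}x\vac.
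\]

\begin{lm}\label{core}
The space $\Fc\vac$ is a core for $S$, and
\begin{equation}\label{iotaA}
\iota(A(u,\varphi))=\int\varphi(t)e^{tL_{-1}}u\,dt.
\end{equation}
There is an antilinear $*$-automorphism $\vartheta$ of $M$ with $\iota(x)^\sharp=\iota(\vartheta(x))$.
\end{lm}

\begin{proof}
If $\eta\perp\Fc\vac$, then the holomorphic function $\bk{e^{zL_{-1}}u|\eta}$ on $\D$ has distributional boundary value $0$ on $I$. So it vanishes for every quasi-primary $u$, and $\eta=0$. By affiliation, $SA\vac=A^\dagger\vac$ for $A\in\Fc$. Thus $\Fc\vac$ is a dense subspace of $\Hc$, contained in the domain of $\Delta^{1/2}$ and invariant under $\Delta^{\im\lambda}$. Hence it is a core.

The function $F(\lambda)=\int\varphi(t)\delta_\lambda'(t)^me^{\delta_\lambda(t)L_{-1}}u\,dt$ is holomorphic for $|\mathrm{Im}\,\lambda|<\pi/2$ and continuous up to the boundary. It satisfies $F(\im\pi/2)=A(u,\varphi)\vac$ and $\Delta^{\im s}F(\lambda)=F(\lambda+2\pi s)$ for real $s$. So $\Delta^{1/4}F(\im\pi/2)=F(0)$, which is \eqref{iotaA}.

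By \eqref{iotaA}, $J\iota(A)=\iota(A^\dagger)=\Theta\iota(A)$ for $A\in\Fc$. Hence $J=\Theta$. The rotation $R=(-1)^{L_0}$ satisfies $RM'R=M$ and $R\Delta R=\Delta^{-1}$. So $\vartheta(x)=RJxJR$ has the required property.
\end{proof}

\subsection{Self-duality}

Extend $\iota$ to a map $M^{\odot k}\to\Hc^{\otimes k}$ from the algebraic tensor power of $M$ to the Hilbert tensor power of $\Hc$.

\begin{df}
Let $\Pc_{k,N}$ be the closed convex cone, in the Hilbert space of $N\times N$ matrices over $\Hc^{\otimes k}$, generated by the matrices
\[
\big(\iota(x_b^*x_a)\big)_{a,b},\qquad x_1,\dots,x_N\in M_0^{\odot k}.
\]
\end{df}

By Kaplansky's density theorem, the cone does not change if $M_0^{\odot k}$ is replaced by $M^{\odot k}$ or by the von Neumann tensor power $M^{\ovl\otimes k}$. So, up to transposition of the indices, $\Pc_{k,N}$ is the \textbf{natural cone} of $M^{\ovl\otimes k}\otimes M_N(\Cbb)$. By the theorem of Araki, Connes and Haagerup \cite[Sec.~2.5.4]{BR87}, it is \textbf{self-dual}: a matrix belongs to $\Pc_{k,N}$ if and only if its inner product with every element of $\Pc_{k,N}$ is $\geq0$.

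For a bounded functional $\lambda$ on $\Hc^{\otimes k}$, define $\widehat\lambda\in\Hc^{\otimes k}$ by $\bk{\widehat\lambda|v}=\lambda(v^\sharp)$, where $\sharp$ acts on each tensor factor. The map $\lambda\mapsto\widehat\lambda$ is a linear isometry, and
\begin{equation}\label{hat}
\widehat{\omega^r_{w,w'}}=\xi_{w,w'}(r).
\end{equation}

\begin{lm}\label{dual}
Let $\lambda_{ab}$ $(1\leq a,b\leq N)$ be bounded functionals on $\Hc^{\otimes k}$. Assume that $\sum_{a,b}\lambda_{ab}(\iota(x_b^*x_a))\geq0$ for all $x_1,\dots,x_N\in M_0^{\odot k}$. Then $(\widehat\lambda_{ab})_{a,b}\in\Pc_{k,N}$.
\end{lm}

\begin{proof}
By Lem.~\ref{core}, applying $\sharp$ to all entries preserves $\Pc_{k,N}$. So for $\eta\in\Pc_{k,N}$ we have $\sum_{a,b}\bk{\widehat\lambda_{ab}|\eta_{ab}}=\sum_{a,b}\lambda_{ab}(\eta_{ab}^\sharp)\geq0$. The lemma follows from self-duality.
\end{proof}

\subsection{Vacuum conformal blocks and the natural cone}

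We recall the setting of \cite[Sec.~2]{HT26a}. The net assigns an algebra $\Ac(L)$ to every oriented smooth closed arc $L$. It assigns a $*$-homomorphism $f_*$ to every orientation-preserving embedding $f$ of arcs, functorially. Let $\underline x=(x_1,\dots,x_l)$ be elements of the algebras of disjoint arcs, each lying in $\D$ or counterclockwise in the unit circle. Henriques and Tener attach to $\underline x$ a vector $|\underline x\rangle\in\Hc$. It equals $x_1\cdots x_l\vac$ when all the arcs lie in the circle.

\begin{thm}[{\cite[Thm.~A, Thm.~B, App.~A]{HT26a}}]\label{HT}
The maps $Y_f$ of \eqref{Yf} extend to bounded operators $\Hc^{\otimes k}\to\Hc$. They are compatible with the composition of embeddings, they depend holomorphically on $f$ in norm, and
\begin{equation}\label{worm}
Y_f\big(|\underline x_1\rangle\otimes\cdots\otimes|\underline x_k\rangle\big)=|f_{1*}\underline x_1,\dots,f_{k*}\underline x_k\rangle.
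\end{equation}
Moreover, $r^{L_0}$ is of trace class on $\Hc$ for $0<r<1$.
\end{thm}

In \cite{HT26a} the operators are defined by \eqref{worm} for any conformal net. App.~A there shows that they act on point insertions by \eqref{Yf}, for the VOA of the net. For our net $\Ac$ this VOA is $\V$, see \cite[Thm.~2.16]{HT26b}.

For a real chart $f$, the embedding $\gamma f\gamma^{-1}:I\to I$ induces a unital $*$-homomorphism $\alpha_f:M_0\to M_0$. Charts with disjoint images give homomorphisms with commuting ranges. For $f(t)=rt$ we write $\alpha_r$. It is implemented by the M\"obius unitary $U_r=U(\gamma_r\gamma^{-1})$.

\begin{pp}\label{vacuum}
Let $f_1,\dots,f_k$ be real charts with disjoint images. For $x_j\in M_0$,
\begin{equation}\label{Yiota}
Y_f\big(\iota(x_1)\otimes\cdots\otimes\iota(x_k)\big)=\iota\big(\alpha_{f_1}(x_1)\cdots\alpha_{f_k}(x_k)\big).
\end{equation}
Consequently $\Gamma_f(\iota(X^*X))\geq0$ for all $X\in M_0^{\odot k}$.
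\end{pp}

\begin{proof}
Let $\underline y=(y_1,\dots,y_l)$ be localized in disjoint closed arcs of $I$, and let $y=y_1\cdots y_l$. We claim that
\begin{equation}\label{diam}
|\gamma^{-1}_*\underline y\rangle=\iota(y).
\end{equation}
Choose a thin closed Jordan neighborhood of a compact subarc of $I$ containing all the arcs. For $\lambda$ near the segment $[0,-\im\pi/2]$, the maps $\frac12\delta_\lambda$ embed this neighborhood into $\D$. By Thm.~\ref{HT}, $F(\lambda)=|(\frac12\delta_\lambda)_*\underline y\rangle$ is holomorphic near the segment. For real $\lambda$ it equals
\[
2^{-L_0}U(\delta_\lambda)y\vac=2^{-L_0}\Delta^{\im\lambda/2\pi}y\vac.
\]
By analytic continuation, $F(-\im\pi/2)=2^{-L_0}\iota(y)$. By \eqref{worm}, also $F(-\im\pi/2)=2^{-L_0}|\gamma_*^{-1}\underline y\rangle$. This proves \eqref{diam}.

Now \eqref{Yiota} follows from \eqref{worm} and \eqref{diam}. Since $\bk{\iota(y)|\vac}=\bk{y\vac|\vac}$, the functional $\Gamma_f\circ\iota$ is the vacuum state composed with a $*$-homomorphism of $M_0^{\odot k}$.
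\end{proof}

\begin{co}\label{handle}
For $0<q<1$ and every unitary automorphism $g$, we have $E_g(q)\in\Pc_{2,1}$.
\end{co}

\begin{proof}
The functional $\lambda(u\otimes v)=\bk{q^{L_0}u|v^\sharp}$ is bounded on $\Hc^{\otimes2}$ because $q^{L_0}$ is of trace class, and $\widehat\lambda=E_1(q)$. By \eqref{Yiota}, $q^{L_0}\iota(x)=\iota(\alpha_q(x))$. So for $X=\sum_{a=1}^Nx_a\otimes y_a$,
\[
\lambda(\iota(X^*X))=\sum_{a,b}\bigbk{\iota\big(\alpha_q(x_b)^*\alpha_q(x_a)\big)\big|\iota\big(\vartheta(y_b)^*\vartheta(y_a)\big)}.
\]
This is the inner product of two elements of $\Pc_{1,N}$, so it is $\geq0$. By Lem.~\ref{dual}, $E_1(q)\in\Pc_{2,1}$.

The unitary $g$ fixes $\vac$ and normalizes each local algebra. Hence $g\iota(x)=\iota(gxg^{-1})$, and $g\otimes1$ preserves $\Pc_{2,1}$.
\end{proof}

\section{Basic conformal blocks lie in the natural cone}\label{basiccone}

\subsection{Smeared creation operators}

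For quasi-primary $w\in\W$ and $\chi\in C_c^\infty(0,\pi)$, put
\[
C(w,\chi)=\int\chi(\theta)C(w,e^{\im\theta})\,d\theta.
\]
On $\V(n)$ this equals $\sum_s\widehat\chi(s-h-n)P_sC(w,1)$, where $\widehat\chi(s)=\int\chi(\theta)e^{\im s\theta}d\theta$ decreases rapidly. By Thm.~\ref{energy}, $C(w,\chi)$ extends to a continuous map $\Hc^\infty\to\Hc_\W^\infty$ with a continuous formal adjoint $\Hc^\infty_\W\to\Hc^\infty$.

Let $\Cc$ be the span of these maps. Since $C(w,z)\vac=e^{-zL_{-1}}w$, the first argument in the proof of Lem.~\ref{core} shows that $\Cc\vac$ is dense in $\Hc_\W$.

\begin{lm}\label{local}
If $C,C'\in\Cc$, then $C'^\dagger C$ commutes on $\Hc^\infty$ with every $A\in\Fc$.
\end{lm}

\begin{proof}
Let $u\in\V(m)\cap\V^\alpha$ be quasi-primary. Applying $e^{-zL_{-1}}$ to \eqref{assoc} gives, for large $\nu\in\alpha+\Zbb$,
\begin{equation}\label{Cloc}
(z+y)^\nu C(w,z)Y(u,y)=(y+z)^\nu Y(u,y)C(w,z).
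\end{equation}
The same holds for $u^\sharp$ and $w'$, with large $\nu'\in-\alpha+\Zbb$.

Put $y=e^{\im\sigma}$, $z=e^{\im\theta}$ and $z'=e^{\im\theta'}$. Then $Y(u,y)^\dagger=y^{2m}Y(u^\sharp,y)$. For homogeneous eigenvectors $v,v'$ of $g$, consider the formal Fourier series
\[
X_1=\bk{C(w,z)Y(u,y)v|C(w',z')v'},\qquad X_2=\bk{C(w,z)v|C(w',z')Y(u,y)^\dagger v'}.
\]
By \eqref{Cloc},
\begin{equation}\label{X12}
(z+y)^\nu\,\ovl{(y+z')^{\nu'}}\,X_1=(y+z)^\nu\,\ovl{(z'+y)^{\nu'}}\,X_2.
\end{equation}
Indeed, both sides equal $(y+z)^\nu\ovl{(y+z')^{\nu'}}\bk{Y(u,y)C(w,z)v|C(w',z')v'}$. By lower truncation, every coefficient of these products is a finite sum.

By Thm.~\ref{WY} and Thm.~\ref{energy}, the coefficients of $X_1$ and $X_2$ grow polynomially. So $X_1,X_2$ are distributions of some finite order $k$ in $(\sigma,\theta,\theta')$. For $\nu,\nu'>k$ the binomial series converge in $C^k$, and \eqref{X12} is an identity of distributions. On $(0,\pi)^3$ both $(z+y)^\nu$ and $(y+z)^\nu$ equal
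\[
e^{\im\nu(\sigma+\theta)/2}\Big(2\cos\frac{\sigma-\theta}2\Big)^\nu,
\]
which is smooth and nowhere zero. The same applies to the other factor. Hence $X_1=X_2$ on $(0,\pi)^3$.

After smearing we get $\bk{CAv|C'v'}=\bk{Cv|C'A^\dagger v'}$. This extends to $v,v'\in\Hc^\infty$ by linearity and continuity.
\end{proof}

\begin{pp}\label{cp}
There is a linear map $\pi$ from $M_0$ to the bounded operators on $\Hc_\W$ such that
\begin{equation}\label{pi}
\bk{\pi(x)C\vac|C'\vac}=\bk{C'^\dagger C\vac|x^*\vac}\qquad(C,C'\in\Cc).
\end{equation}
It satisfies $\sum_{a,b}\bk{\pi(x_b^*x_a)\eta_a|\eta_b}\geq0$ for all finite families $x_a\in M_0$ and $\eta_a\in\Hc_\W$.
\end{pp}

\begin{proof}
Step 1. Let $\Phi=C'^\dagger C$, and let $x\in M_0$ satisfy $x\vac\in\Hc^\infty$. We show that $\Phi x\vac=x\Phi\vac$. By Lem.~\ref{local}, the identity
\begin{equation}\label{Sadj}
\bk{S\eta|\Phi^\dagger\vac}=\bk{\Phi\vac|\eta}
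\end{equation}
holds for $\eta\in\Fc\vac$. By Lem.~\ref{core} it holds on the domain of $S$.

Let $A=A(u,\varphi)$. Its closure is affiliated with $M$, so for $y\in M'$,
\[
\bk{A^\dagger x\vac|y\vac}=\bk{x\vac|yA\vac}=\bk{y^*\vac|x^*A\vac}.
\]
Since $S$ is the adjoint of the Tomita operator of $M'$, this means that $x^*A\vac$ is in the domain of $S$, with image $A^\dagger x\vac$. Hence, by Lem.~\ref{local} and \eqref{Sadj},
\[
\bk{\Phi x\vac|A\vac}=\bk{x\vac|A\Phi^\dagger\vac}=\bk{A^\dagger x\vac|\Phi^\dagger\vac}=\bk{\Phi\vac|x^*A\vac}=\bk{x\Phi\vac|A\vac}.
\]
The claim follows because $\Fc\vac$ is dense.

Step 2. Let $C_a\in\Cc$ and $x_a\in M_0$. If all $x_a\vac$ are smooth, Step 1 gives
\begin{equation}\label{sos}
\sum_{a,b}\bk{x_aC_b^\dagger C_a\vac|x_b\vac}=\Big\|\sum_aC_ax_a\vac\Big\|^2\geq0.
\end{equation}
Any $x\in M_0$ is a strong limit of its smooth averages over small rotations. These averages lie in $M_0$ and send $\vac$ into $\Hc^\infty$. So the left side of \eqref{sos} is $\geq0$ for all $x_a\in M_0$.

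If $0\leq x\leq1$, we apply this to $x^{1/2}$ and $(1-x)^{1/2}$ and get $0\leq\bk{C^\dagger C\vac|x\vac}\leq\|C\vac\|^2$. So \eqref{pi} defines a bounded form on the dense space $\Cc\vac$, and hence a bounded operator $\pi(x)$. The asserted inequality has just been proved for $\eta_a\in\Cc\vac$, and it extends by continuity.
\end{proof}

\subsection{Continuation to the interior}

\begin{thm}\label{leaf}
For $0<r<1$, $x\in M_0$ and all $w,w'\in\W$,
\begin{equation}\label{omegapi}
\omega^r_{w,w'}(\iota(x))=\bk{\pi(\alpha_r(x))w|w'}.
\end{equation}
Consequently $\big(\xi_{w_a,w_b}(r)\big)_{a,b}\in\Pc_{1,N}$ for all $w_1,\dots,w_N\in\W$.
\end{thm}

\begin{proof}
Let $w,w'$ be quasi-primary, and let $C=C(w,\chi)$ and $C'=C(w',\chi')$. Recall that $\Lambda_{z,\zeta}$ is $(1-z\zeta)^{-h-h'}$ times an $\Hc^*$-valued function which is holomorphic near $z,\ovl\zeta\in I$. So the boundary value
\[
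\Lambda[\chi,\chi']=\lim_{\rho\uparrow1}\iint\chi(\theta)\ovl{\chi'(\theta')}\,\Lambda_{\rho e^{\im\theta},\,\rho e^{-\im\theta'}}\,d\theta\,d\theta'
\]
exists in $\Hc^*$.

Let $A=A(u,\varphi)$. By M\"obius covariance, $A_r=U_rAU_r^*$ is the element $\int\varphi(t)\gamma_r'(t)^mY(u,\gamma_r(t))dt$ of $\Fc$. By \eqref{T1} and the energy bounds, $\bk{CA_r\vac|C'\vac}$ is the limit as $\rho\uparrow1$ of
\[
\iiint\varphi(t)\chi(\theta)\ovl{\chi'(\theta')}\,\gamma_r'(t)^m\,T_u\big(\rho^2\gamma_r(t),\rho e^{\im\theta},\rho e^{-\im\theta'}\big)\,dt\,d\theta\,d\theta'.
\]
On the supports of the test functions, the factors of $T_u$ that involve its first argument are smooth up to the boundary. So the limit is unchanged if $\rho^2\gamma_r(t)$ is replaced by $\gamma_r(t)$. By \eqref{LT} and \eqref{iotaA}, it equals $\Lambda[\chi,\chi'](\iota(A))$. Using Lem.~\ref{local}, we obtain
\[
\bk{C'^\dagger C\vac|U_rS\eta}=\Lambda[\chi,\chi'](\Delta^{1/4}\eta)
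\]
for $\eta=A\vac$. Both sides are continuous in the graph norm of $S$. By Lem.~\ref{core} we may therefore take $\eta=x\vac$. In view of \eqref{pi}, this gives
\[
\bk{\pi(\alpha_r(x))C\vac|C'\vac}=\Lambda[\chi,\chi'](\iota(x)).
\]

Now consider the function
\[
\Lambda_{z,\zeta}(\iota(x))-\bigbk{\pi(\alpha_r(x))e^{-zL_{-1}}w\big|e^{-\ovl\zeta L_{-1}}w'}.
\]
It is holomorphic on the connected domain $z,\ovl\zeta\in H\cap\D$, and it grows at most polynomially towards the boundary set $z,\ovl\zeta\in I$. We have shown that its distributional boundary value on this set is zero. By the edge-of-the-wedge uniqueness theorem \cite[Sec.~2-5]{SW64}, it vanishes identically. Expanding at $z=\zeta=0$ and using \eqref{taylor}, we get \eqref{omegapi} for the vectors $L_{-1}^jw$ and $L_{-1}^kw'$, and hence in general.

By \eqref{omegapi} and Prop.~\ref{cp}, the functionals $\lambda_{ab}=\omega^r_{w_a,w_b}$ satisfy the assumption of Lem.~\ref{dual}. The last assertion follows from \eqref{hat}.
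\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Part I}

We prove convergence and semidefiniteness. For $0<r<1$, the vectors $\xi_{w,w'}(r)$ and $E_g(r)$ have finite norm by Prop.~\ref{bounded} and Cor.~\ref{handle}. The functional $\Gamma_f$ is bounded by Thm.~\ref{HT}. So the coefficients of \eqref{B} of total degree $l$ are $O(r^{-l})$ for every $r<1$. Hence the series converges absolutely on $\D^{n+p}$.

Fix $q\in(0,1)^{n+p}$ and $\mathbf w=\sum_{a=1}^Nw_{1,a}\otimes\cdots\otimes w_{n,a}$. Then
\[
B_q(\mathbf w,\mathbf w)=\sum_{a,b}\Gamma_f\Big(\bigotimes_{j=1}^n\xi_{w_{j,a},w_{j,b}}(q_j)\otimes\bigotimes_{j=1}^pE_{g_j}(q_{n+j})\Big).
\]
The right side is a continuous multilinear function of $n$ matrices and $p$ vectors. The matrices lie in $\Pc_{1,N}$ by Thm.~\ref{leaf}, and the vectors lie in $\Pc_{2,1}$ by Cor.~\ref{handle}. So it suffices to check that this function is $\geq0$ on generators $(\iota(x_{j,b}^*x_{j,a}))_{a,b}$ and $\iota(y_j^*y_j)$ of these cones. Its value on them is
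\[
\Gamma_f(\iota(X^*X)),\qquad X=\sum_ax_{1,a}\otimes\cdots\otimes x_{n,a}\otimes y_1\otimes\cdots\otimes y_p,
\]
which is $\geq0$ by Prop.~\ref{vacuum}. Thus $B_q$ is positive semidefinite, and in particular Hermitian.

\subsection{Part II}

Let $n=0$, and write $Z(q)$ for the number $B_q$. We prove $Z(q)>0$ by induction on $p$. For $p=0$ we have $Z=1$. Let $p\geq1$, and suppose that $Z(q)=0$ for some $q\in(0,1)^p$.

Fix $q_1<\rho<1$. Choose $\rho<t_l<\cdots<t_1<1$ and a small $\varepsilon>0$. Let $\widetilde f$ be obtained from $f$ by replacing $f_1$ with the $l+1$ real charts
\[
t\mapsto f_1(t_j+\varepsilon t)\quad(1\leq j\leq l),\qquad t\mapsto f_1(\rho t).
\]
Define a bounded functional on $\Hc^{\otimes l}$ by
\[
\widetilde Z(\eta)=\Gamma_{\widetilde f}\big(\eta\otimes E_{g_1}(q_1/\rho)\otimes E_{g_2}(q_2)\otimes\cdots\otimes E_{g_p}(q_p)\big).
\]
As in Part I, $\widetilde Z\circ\iota$ is a positive functional on $M_0^{\odot l}$. Its value at $1$ is $Z(q)=0$. By the Cauchy--Schwarz inequality it vanishes. Since $\iota$ has dense range, $\widetilde Z=0$.

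By the composition law in Thm.~\ref{HT}, the equation $\widetilde Z(\mathbf c\otimes\cdots\otimes\mathbf c)=0$ reads
\[
\Gamma_f\Big(\big(Y(\mathbf c,t_1)\cdots Y(\mathbf c,t_l)\rho^{L_0}\otimes1\big)E_{g_1}(q_1/\rho)\otimes E_{g_2}(q_2)\otimes\cdots\otimes E_{g_p}(q_p)\Big)=0.
\]
By the energy bounds, the Laurent series $Y(\mathbf c,t_1)\cdots Y(\mathbf c,t_l)\rho^{L_0}$ converges in operator norm on the domain $\rho<|t_l|<\cdots<|t_1|<1$. The left side vanishes at all positive real points of this domain, so all its Laurent coefficients vanish. The coefficient of $(t_1\cdots t_l)^{-2}$ is $(q_1\partial_{q_1})^lZ(q)$.

As $l$ is arbitrary, $Z$ vanishes identically as a function of $q_1\in\D$. But $E_{g_1}(0)=\vac\otimes\vac$, so its value at $q_1=0$ is a sewn form with $p-1$ handles. This value is positive by induction, a contradiction.

\subsection{Part III}

Let $n$ be arbitrary, and suppose that $B_q(\mathbf w,\mathbf w)=0$ for some $\mathbf w\neq0$. By Part I and the Cauchy--Schwarz inequality, $B_q(\mathbf w,\mathbf w')=0$ for all $\mathbf w'$.

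Write $\mathbf w=\sum_aw_{1,a}\otimes\cdots\otimes w_{n,a}$ with homogeneous factors, using only the multi-weights at which $\mathbf w$ has a non-zero component. Let $(h_1,\dots,h_n)$ be the lexicographically largest of these, and let $\mathbf w_0\neq0$ be the corresponding component.

Choose quasi-primary vectors $w_j'\in\W_j$ of weights $h_j'$. We use the notation of Lem.~\ref{collide}, with $r=q_j$ in the $j$-th factor. The Taylor coefficients at $0$ of
\[
F(\zeta_1,\dots,\zeta_n)=\sum_a\Gamma_f\Big(\bigotimes_{j=1}^n\widehat{\lambda_{w_{j,a},w_j'}(\zeta_j)}\otimes\bigotimes_{j=1}^pE_{g_j}(q_{n+j})\Big)
\]
are of the form $B_q(\mathbf w,\mathbf w')$. Hence $F(-\im s_1,\dots,-\im s_n)=0$ for all $s_j\geq0$.

Multiply by $s_1^{h_1'-h_1}$ and let $s_1\to\infty$. Then do the same for $s_2,\dots,s_n$ in turn. By Lem.~\ref{collide}, only $\mathbf w_0$ survives, and we get
\[
Z\cdot\bigbk{(e^{\im L_1}\otimes\cdots\otimes e^{\im L_1})\mathbf w_0\,\big|\,w_1'\otimes\cdots\otimes w_n'}=0.
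\]
Here $Z$ is the sewn form of the datum with the first $n$ charts removed. By Part II, $Z>0$. Since $\mathbf w_0$ is homogeneous in each factor, it is orthogonal to all vectors $L_{-1}^{k_1}w_1'\otimes\cdots\otimes L_{-1}^{k_n}w_n'$. These vectors span $\W_\bullet$, so $\mathbf w_0=0$. This contradiction completes the proof of Thm.~\ref{main}.\qed

\section{Application to fusion products and twisted characters}

For $0<c<1$ and small $\varepsilon>0$, put $\sigma(t)=\varepsilon/(1-t)$. The real charts
\[
f_1(t)=\sigma(\sqrt c\,t),\qquad f_2(t)=\sigma\big(-1/(\sqrt c\,t)\big)
\]
have disjoint images. By the M\"obius invariance of vacuum correlation functions,
\begin{equation}\label{twopt}
\Gamma_f(u\otimes v)=\bk{c^{L_0}u|v^\sharp}.
\end{equation}

\begin{co}\label{fusion}
Let $\W_1,\W_2$ be unitary twisted modules of a simple unitary VOA. Then the series \eqref{two} converges absolutely for $|q|<1$, and for $0<q<1$ it is an inner product on $\W_1\otimes\W_2$.
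\end{co}

\begin{proof}
Take $n=2$ and $p=0$ in Thm.~\ref{main}. By \eqref{twopt}, the sewn form is \eqref{two} with $q=cq_1q_2$.
\end{proof}

\begin{rem}
For untwisted modules, \eqref{two} is the form $\phi_q$ from the introduction of \cite{Gui23}, transported by the unitary $e^{\im\pi L_0}\otimes1$. This rotation only converts the gluing $tt'=q$ used there into $tt'=-q$. So any two unitary modules of any simple unitary VOA have geometrically positive fusion. Combined with \cite[Cor.~8.4]{Gui23}, this removes the irreducibility assumption from \cite[Thm.~8.6]{Gui23}. That consequence, which concerns strongly rational VOAs, is contained in \cite{OAI26}.
\end{rem}

\begin{co}
For every unitary automorphism $g$ of a simple unitary VOA $\V$ and every $0<q<1$, we have $\mathrm{Tr}_\V(g\,q^{L_0})>0$.
\end{co}

\begin{proof}
Take $n=0$ and $p=1$ in Thm.~\ref{main}. By \eqref{twopt}, $\Gamma_f(E_g(q_1))=\mathrm{Tr}_\V\big(g\,(cq_1)^{L_0}\big)$.
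\end{proof}

\end{document}
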